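\documentclass[11pt]{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{conj}[thrm]{Conjecture}

\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{exmple}[thrm]{Example}
\newtheorem{ques}[thrm]{Question}

\DeclareMathOperator{\mc}{mc}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ht}{Ht}

\begin{document}

\title{The possible Iitaka dimensions of cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which real numbers occur as the Iitaka dimension of a numerical cycle class. In every codimension $c \geq 2$, the positive values are exactly the numbers $x \geq c$ that are upper limits of computable sequences of rational numbers. All such numbers in a bounded interval occur on a single smooth projective variety. This disproves Lehmann's integrality conjecture and answers negatively his question on the finiteness of the set of values in a fixed dimension.
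\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective variety of dimension $n$, and let $\alpha \in N_{k}(X)_{\mathbb{Z}}$ be a numerical class of $k$-cycles, where $k<n$. The mobility count $\mc(\alpha)$ is the largest $N$ for which one can pass an effective cycle of class $\alpha$ through $N$ general points of $X$. It stands in for the dimension of a linear series, and \cite{lehmann17} uses it to extend the Iitaka dimension from divisors to all cycles.

\begin{defn}[\cite{lehmann17} Definition 1.1]
If no positive multiple of $\alpha$ is effective, then $\kappa(\alpha) = -\infty$. Otherwise
\begin{equation*}
\kappa(\alpha) = (n-k) \sup \left\{ r \geq 0 \, \left| \, \limsup_{j \to \infty} \frac{\mc(j\alpha)}{j^{r}} > 0 \right. \right\},
\end{equation*}
where the supremum of the empty set is $0$.
\end{defn}

A positive Iitaka dimension always lies in $[n-k,n]$. The central problem of \cite{lehmann17} is to find out which numbers occur. That paper shows that finite values are integers for divisors, for curves, and for Schubert classes on $G(2,n)$, and it poses the following conjecture and question.

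\begin{conj}[\cite{lehmann17} Conjecture 1.2] \label{integerconj}
Every finite Iitaka dimension is an integer.
\end{conj}

\begin{ques}[\cite{lehmann17} Section 1] \label{finiteques}
Is the set of Iitaka dimensions finite once $n$ and $k$ are fixed?
\end{ques}

Conjecture \ref{integerconj} fails for a simple reason: the product of the two hyperplane classes on $\mathbb{P}^{2} \times \mathbb{P}^{3}$ has Iitaka dimension $12/5$ (Example \ref{p2p3}). Examples of this kind leave room for a structure theory in which the values are rational with bounded denominators. We show that there is no such theory, by finding the exact set of values.

\begin{defn}
A real number is \emph{limsup-computable} if it equals $\limsup_{j} r_{j}$ for a sequence of rational numbers such that $j \mapsto r_{j}$ is computed by a Turing machine.
\end{defn}

These are the $\Pi_{2}$ real numbers of \cite{zw01}. They include all real algebraic numbers, $e$ and $\pi$. They also include numbers that cannot be computed to arbitrary precision, such as $\sum_{i \in K} 2^{-i}$ where $K$ is the halting set.

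\begin{thrm} \label{mainthrm}
Let $c \geq 2$ be an integer. A positive real number $x$ is the Iitaka dimension of a codimension $c$ class on a complex projective variety if and only if $x \geq c$ and $x$ is limsup-computable.
\end{thrm}

Together with the case of divisors \cite[Section 4]{lehmann17}, this describes the set of values in every codimension. Moreover the variety does not need to depend on $x$.

\begin{thrm} \label{singlethrm}
Let $2 \leq c \leq B$ be integers. There is a smooth projective variety $X$ such that every limsup-computable $x \in [c,B]$ is the Iitaka dimension of an effective codimension $c$ class on $X$. One can take $\dim X \leq 3B + n_{0}$, where $n_{0}$ is an absolute constant.
\end{thrm}

Thus on one fixed variety the Iitaka dimensions of integral classes can be dense in an interval and can include transcendental and non-computable numbers.

\subsection{Diophantine equations}

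We prove these results by showing that the effective cone in codimension two encodes the integer solutions of polynomial equations. A \emph{quadratic datum} $(\Sigma,f)$ in $t$ variables consists of the set $\Sigma \subset \mathbb{Z}^{t}$ of common zeros of finitely many integer polynomials of degree $\leq 2$, and an integer polynomial $f$ of degree $\leq 2$ which is not bounded above on $\Sigma$. Set $h(v) = 1 + |v|^{2}$ and
\begin{equation*}
\rho(\Sigma,f) = \limsup_{v \in \Sigma, \, |v| \to \infty} \frac{\log \max\{f(v),1\}}{\log h(v)} \in [0,1].
\end{equation*}

\begin{thrm} \label{geomthrm}
For all integers $\nu \geq 2$ and $t \geq 1$ there is a smooth projective variety $X_{\nu,t}$ of dimension $2(\nu+t+2)$ with the following property. For each quadratic datum $(\Sigma,f)$ in $t$ variables there is an effective codimension two class $\alpha$ on $X_{\nu,t}$ with
\begin{equation*}
\kappa(\alpha) = \max \{ 2, \, \nu \, \rho(\Sigma,f) \}.
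\end{equation*}
\end{thrm}

\begin{exmple} \label{pellintro}
A Pell equation gives data in five variables with $\rho = \frac{1}{2} + \frac{1}{2q}$ for every positive integer $q$ (Example \ref{pellexample}). So all the numbers $2 + 2/q$ occur on the $22$-dimensional variety $X_{4,5}$. This answers Question \ref{finiteques} without any use of computability theory.
\end{exmple}

The variety $X_{\nu,t}$ is a blow-up of a product $Y \times Y$. If $Z \subset Y$ is a divisor, the class of the strict transform of $Z \times Z$ under the blow-up of the diagonal records both $[Z] \otimes [Z]$ and $[Z]$. Linear functions of cycle classes therefore become inhomogeneous quadratic functions of $[Z]$. A function such as $a(a-1)$ is non-negative on the integers although it is not non-negative on the reals, and we use a function of this kind to cut out a face of the effective cone. The divisors $Z$ belonging to this face are too small to break into pieces, but they still move in arbitrarily large linear series. Their classes form a set on which we can then impose arbitrary quadratic equations.

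The second ingredient is arithmetic.

\begin{thrm} \label{ariththrm}
There is an integer $t$ such that every limsup-computable number in $(0,1]$ equals $\rho(\Sigma,f)$ for some quadratic datum in $t$ variables.
\end{thrm}

This integer $t$ comes from a universal Diophantine equation, and we have not computed it or $n_{0}$. Our construction says nothing about Conjecture \ref{integerconj} for classes of surfaces.

\subsection{Earlier work}

The mobility count was studied in \cite{lehmann16}. Recently \cite{kyaw26} examined the behavior of the Iitaka dimension under $\sigma$-decompositions. Non-integral growth was found by \cite{lesieutre22} for real divisors perturbed by an ample divisor; our classes are integral and are not perturbed. The flat bundle in Section \ref{divisorsec} is an equivariant version of Mumford's example \cite[Section 1.5]{lazarsfeld04}. The form of Theorem \ref{mainthrm} has a precedent in the description of entropies of subshifts of finite type in \cite{hm10}.

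Section \ref{arithsec} combines the Pell equation method going back to \cite{robinson52} with comparisons of heights on an elliptic curve. Such comparisons were used for Hilbert's tenth problem in \cite{gpv23}. They also underlie the recent proof of Matiyasevich's single-fold conjecture in \cite{openai26}, simplified in \cite{co26}. Proposition \ref{finitefold} below is a weak form of that theorem and is not new. We include its proof because it follows quickly from a bound on the size of solutions that we need in any case.

\section{Background} \label{backgroundsec}

All varieties are defined over $\mathbb{C}$. We write $F \lesssim G$ if $F$ is at most a constant multiple of $G$, and $F \asymp G$ if also $G \lesssim F$. The constants may depend on the ambient variety and on any fixed $\epsilon > 0$, collection of subvarieties or quadratic datum.

In this section $X$ is smooth and projective of dimension $n$. We fix an ample divisor $H$ and set $\deg \gamma = H^{k} \cdot \gamma$ for $\gamma \in N_{k}(X)$. For any norm on $N_{k}(X)$, effective classes satisfy $\| \gamma \| \asymp \deg \gamma$. Indeed, every real $(k,k)$-form is bounded by a multiple of the $k$th power of a K\"ahler form.

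\subsection{Mobility counts}

Since Chow varieties are proper, the $N$-tuples of points lying on an effective cycle of class $\gamma$ form a closed subset of $X^{N}$. There are only countably many classes. Hence an effective cycle of class $\gamma$ contains at most $\mc(\gamma)$ points of a very general finite subset of $X$.

By \cite[Proposition 5.1]{lehmann16} we have $\mc(\gamma) \lesssim (\deg \gamma)^{n/(n-k)}$, and complete intersections attain this rate on projective space. When $\kappa(\alpha) > 0$ the definition can be rewritten as
\begin{equation} \label{logformula}
\kappa(\alpha) = (n-k) \limsup_{j \to \infty} \frac{\log \mc(j\alpha)}{\log j}.
\end{equation}

\subsection{Extremal collections}

Let $\mathcal{S}$ be a collection of irreducible $k$-dimensional subvarieties of $X$. An $\mathcal{S}$-cycle is an effective cycle whose components belong to $\mathcal{S}$.

\begin{defn}
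The collection $\mathcal{S}$ is \emph{extremal} if every effective cycle that is numerically equivalent to an $\mathcal{S}$-cycle is itself an $\mathcal{S}$-cycle.
\end{defn}

The collection of all $k$-dimensional subvarieties is extremal. Suppose that $\mathcal{S}$ is extremal and that a linear function $\lambda$ on $N_{k}(X)$ is non-negative on the members of $\mathcal{S}$. Then the members on which $\lambda$ vanishes again form an extremal collection. We call this operation \emph{cutting by $\lambda$}.

Now assume that $\mathcal{S}$ is extremal and that its members cover a very general point. Let $\mu_{\mathcal{S}}(N)$ be the least degree of the class $\gamma$ of an $\mathcal{S}$-cycle with $\mc(\gamma) \geq N$. Equivalently, it is the least degree of an $\mathcal{S}$-cycle through $N$ very general points. Set
\begin{equation*}
\theta(\mathcal{S}) = \liminf_{N \to \infty} \frac{\log \mu_{\mathcal{S}}(N)}{\log N}.
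\end{equation*}
We have $(n-k)/n \leq \theta(\mathcal{S}) \leq 1$, the second inequality because $\mu_{\mathcal{S}}(N) \leq N \mu_{\mathcal{S}}(1)$. We will bound $\theta$ from below one component at a time. If $r \geq 1$ and each $V \in \mathcal{S}$ contains $\lesssim (\deg V)^{r}$ points of a very general finite set, then the same holds for all $\mathcal{S}$-cycles, and so $\theta(\mathcal{S}) \geq 1/r$.

\begin{lem} \label{facelem}
For $\mathcal{S}$ as above, there is an $\mathcal{S}$-cycle whose class $\alpha$ satisfies $\kappa(\alpha) = (n-k)/\theta(\mathcal{S})$.
\end{lem}

\begin{proof}
The classes of the members of $\mathcal{S}$ generate a subgroup $L$ of the lattice $N_{k}(X)_{\mathbb{Z}}$. Choose $V_{1},\ldots,V_{s} \in \mathcal{S}$ whose classes generate $L$, and set $\alpha = \sum [V_{i}]$. By expressing a basis of $L$ in these generators, we can write each $\gamma \in L$ as $\sum n_{i}[V_{i}]$ with integers $|n_{i}| \lesssim \| \gamma \|$. So there is a positive integer $q$ such that $q (\deg \gamma) \alpha - \gamma$ is an effective class whenever $\gamma$ is the class of an $\mathcal{S}$-cycle. It follows that
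\begin{equation*}
\mc(q \mu_{\mathcal{S}}(N) \alpha) \geq N.
\end{equation*}
On the other hand $j \alpha$ is the class of an $\mathcal{S}$-cycle, so $\mu_{\mathcal{S}}(\mc(j\alpha)) \leq j \deg \alpha$ for large $j$. Now apply \eqref{logformula}.
\end{proof}

\subsection{Products}

The next lemma will let us raise the codimension.

\begin{lem} \label{productlem}
Let $\mathcal{S}$ be as above and let $0 < e \leq B$ be integers. Let $\mathcal{S}'$ consist of the subvarieties $V \times W \subset X \times \mathbb{P}^{B}$, where $V \in \mathcal{S}$ and $W$ is irreducible of codimension $e$. Then $\mathcal{S}'$ is extremal and
\begin{equation*}
\theta(\mathcal{S}') = \min \{ 1, \, \theta(\mathcal{S}) + e/B \}.
\end{equation*}
\end{lem}

\begin{proof}
Let $H_{1}$ and $H_{2}$ be the pullbacks of $H$ and of the hyperplane class, and set $k' = k + B - e$. Suppose an irreducible $k'$-fold has an $i$-dimensional image in $X$, or a $(k'-i)$-dimensional image in $\mathbb{P}^{B}$. Then it meets $H_{1}^{i}H_{2}^{k'-i}$ positively. So cutting by $\sum_{i \neq k} H_{1}^{i}H_{2}^{k'-i}$ leaves exactly the products $V \times W$ with $\dim V = k$. Intersecting $V \times W$ with $H_{2}^{B-e}$ and pushing forward to $X$ gives $(\deg W)[V]$. Hence the extremality of $\mathcal{S}$ implies that of $\mathcal{S}'$.

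We have $\deg (V \times W) \asymp \deg V \deg W$. Using complete intersections in $\mathbb{P}^{B}$ we get $\mu_{\mathcal{S}'}(N) \lesssim \mu_{\mathcal{S}}(N) N^{e/B}$. Conversely, if $V \times W \in \mathcal{S}'$ contains $N$ points of a very general finite set, then $\deg V \gtrsim N^{\theta(\mathcal{S}) - \epsilon}$ and $\deg W \gtrsim N^{e/B}$. The formula follows.
\end{proof}

\begin{exmple} \label{p2p3}
The collection of all curves in $\mathbb{P}^{2}$ has $\theta = 1/2$. Taking $e = 1$ and $B = 3$ gives $\theta(\mathcal{S}') = 5/6$. The class of an $\mathcal{S}'$-cycle is a multiple of $H_{1}H_{2}$. Since $\kappa$ is unchanged by rescaling \cite[Lemma 3.1]{lehmann17}, we get $\kappa(H_{1}H_{2}) = 12/5$.
\end{exmple}

\section{Invariant divisors} \label{divisorsec}

Fix $\nu \geq 2$ and $t \geq 1$. In this section we construct a variety $Y$ with an action of the quaternion group $G = \{ \pm 1, \pm i, \pm j, \pm k \}$ and study its invariant divisors. We use the fact that $H^{2}(G,\mathbb{C}^{*}) = 0$. It implies that a line bundle on a projective $G$-variety admits a linearization as soon as its isomorphism class is invariant.

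\subsection{A flat bundle}

Consider the cocompact Fuchsian group
\begin{equation*}
\Lambda = \langle \gamma_{1}, \gamma_{2} \mid [\gamma_{1},\gamma_{2}]^{2} = 1 \rangle
\end{equation*}
acting on the upper half plane $\mathbb{H}$. The quotient $\overline{C} = \mathbb{H}/\Lambda$ has genus one, and the non-trivial point stabilizers are the conjugates of $\langle [\gamma_{1},\gamma_{2}] \rangle$. Map $\Lambda$ onto $G$ by $\gamma_{1} \mapsto i$ and $\gamma_{2} \mapsto j$. The commutator maps to $-1$, so the kernel $\Pi$ acts freely. The curve $C = \mathbb{H}/\Pi$ is a $G$-cover of $\overline{C}$ with four ramification points, each with stabilizer $\{ \pm 1 \}$. In particular $\deg K_{C} = 4$, and every $G$-orbit on $C$ has $4$ or $8$ points.

\begin{lem} \label{replem}
There is a homomorphism $\tau: \Lambda \to U(\nu+1)$ with dense image such that the involution $\sigma = \tau([\gamma_{1},\gamma_{2}])$ has a non-zero fixed vector.
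\end{lem}

\begin{proof}
Let $T$ be the diagonal torus and let $\zeta$ be a primitive $(\nu+1)$st root of unity. Choose $S = \diag(s_{0},\ldots,s_{\nu})$ generating a dense subgroup of $T$ and close to $\diag(1,\zeta,\ldots,\zeta^{\nu})$. Since $\nu \geq 2$, the origin is interior to the convex hull of the $s_{i}$. So $\sum p_{i}s_{i} = 0$ for some positive numbers $p_{i}$ with sum $1$.

Let $R$ be the reflection $1 - 2uu^{*}$ in the unit vector $u = (\sqrt{p_{i}})$. Then $SRS^{-1}$ is the reflection in $Su$, and $Su$ is orthogonal to $u$. Thus $[S,R]$ is an involution whose fixed space has dimension $\nu - 1$. Set $\tau(\gamma_{1}) = S$ and $\tau(\gamma_{2}) = R$.

The complexified Lie algebra of the closure of the image is stable under $T$ and $R$, and contains the diagonal matrices. Choose $i$ with $p_{i} \neq 1/2$ and conjugate the $i$th diagonal matrix unit by $R$. All entries of the result are non-zero. Decomposing it under $T$ shows that the Lie algebra contains every matrix unit.
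\end{proof}

Let $\mathcal{E} = (\mathbb{H} \times \mathbb{C}^{\nu+1})/\Pi$ be the associated flat bundle on $C$. It is $G$-linearized. The group $\tau(\Pi)$ is still dense in $U(\nu+1)$, because $\Pi$ has finite index. By \cite{ns65}, bundles associated to unitary representations are semistable of degree $0$, and are stable if the representation is irreducible. So every $\Sym^{i}\mathcal{E} \otimes \Sym^{m}\mathcal{E}$ is semistable of degree $0$, and every $\Sym^{m}\mathcal{E}$ is stable.

\subsection{The variety $Y$}

Choose an elliptic curve $E$ with $\End(E) = \mathbb{Z}$ and $\Hom(J(C),E) = 0$. Set
\begin{equation*}
P = \mathbb{P}(\mathcal{E}), \qquad A = E^{t+1}, \qquad Y = P \times A.
\end{equation*}
Our convention is that $\mathcal{O}_{P}(m)$ pushes forward to $\Sym^{m}\mathcal{E}$. The dimension of $Y$ is $d = \nu + t + 2$. We index the factors of $A$ by $0,\ldots,t$. Choose an isomorphism $G/\{\pm 1\} \cong E[2]$ and let $G$ act on $A$ by translating the $0$th coordinate. Then $G$ acts diagonally on $Y$, and it acts trivially on $N^{1}(Y)$.

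A vector $w \in \mathbb{Z}^{t+1}$ defines a homomorphism $w: A \to E$. The N\'eron--Severi group of $A$ is the group of symmetric integer matrices of size $t+1$, in such a way that the pullback of a point under $w$ corresponds to $ww^{T}$ (see \cite[Section 5.2]{bl04}). Effective divisors have positive semidefinite matrices, and the $00$ entry is the degree on the $0$th factor.

Since $\Hom(J(C),A) = 0$, each line bundle on $Y$ is uniquely of the form $\mathcal{O}_{P}(m) \otimes L_{C} \otimes L_{A}$ with $L_{C} \in \Pic(C)$ and $L_{A} \in \Pic(A)$. Its space of sections is
\begin{equation} \label{kunneth}
H^{0}(C,\Sym^{m}\mathcal{E} \otimes L_{C}) \otimes H^{0}(A,L_{A}),
\end{equation}
which is read as $0$ for $m<0$. We use coordinates $(m,a,M)$ on $N^{1}(Y)$, where
\begin{equation*}
a = \tfrac{1}{4} \deg L_{C}, \qquad M = \tfrac{1}{2} (\textrm{matrix of } L_{A}),
\end{equation*}
and we write $b = M_{00}$.

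\begin{lem} \label{divisorlem}
Let $D$ be an effective divisor on $Y$.
\begin{enumerate}
\item We have $m \geq 0$ and $a \geq 0$, and $M$ is positive semidefinite. If $a = 0$, then $D$ is pulled back from $A$.
\item If $D$ is $G$-invariant, then $a$ and $b$ are integers and $(a,b) \neq (0,1)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Both factors in \eqref{kunneth} are non-zero, and semistability gives $a \geq 0$. If $a = 0$, then the stable bundle $\Sym^{m}\mathcal{E}$ contains a line bundle of degree $0$. This forces $m = 0$ and $L_{C} \cong \mathcal{O}_{C}$.

(2) The isomorphism classes of $L_{C}$ and $L_{A}$ are invariant. So $L_{C}$ is linearizable, and by Hilbert's Theorem 90 it has a non-zero invariant rational section. Its degree is then an integral combination of orbit sizes, so $a \in \mathbb{Z}$. The restriction of $L_{A}$ to the $0$th factor is invariant under translation by $E[2]$. Its degree $2b$ is therefore even.

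If $a=0$, then $D$ comes from an invariant divisor on $A$. This meets a general translate of the $0$th factor in a sum of $E[2]$-orbits, so $2b$ is divisible by $4$.
\end{proof}

For $m \in \mathbb{Z}_{\geq 0}$ and $v \in \mathbb{Z}^{t}$, let $\xi(m,v)$ be the class with coordinates $(m,1,ww^{T})$, where $w = (1,v)$. It has $a = b = 1$. The next lemma shows that its invariant members are indecomposable, and yet they can move a great deal.

\begin{lem} \label{sectionlem}
The following hold, with constants independent of $m$ and $v$.
\begin{enumerate}
\item Any invariant effective divisor of class $\xi(m,v)$ is the reduced sum of a single $G$-orbit of prime divisors.
\item Some linearized line bundle of class $\xi(m,v)$ has $\gtrsim (m+1)^{\nu}$ linearly independent invariant sections.
\item $\mc(\xi(m,v)) \lesssim (m+1)^{\nu}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write the divisor as a sum of reduced orbits, with repetitions allowed. By Lemma \ref{divisorlem}, one summand has $(a,b) = (1,1)$ and any other has $(a,b) = (0,0)$. A summand of the second kind is pulled back from $A$, so its matrix $M'$ is non-zero. Both $M'$ and $ww^{T} - M'$ are positive semidefinite, so $M'$ is a positive multiple of $ww^{T}$. This contradicts $M'_{00} = 0$.

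(2) Let $G$ act on $E$ through $E[2]$, so that $w: A \to E$ is equivariant. A line bundle $L$ of degree $2$ on $E$ is invariant, and we choose a linearization. There is no invariant divisor of degree $2$ on $E$. Hence $U = H^{0}(E,L)$ is the two-dimensional irreducible representation of $G$, and $-1 \in G$ acts on it as $-\mathrm{id}$. The bundle $\mathcal{O}_{P}(m) \otimes K_{C} \otimes w^{*}L$ has class $\xi(m,v)$. Its invariant sections include those of the bundle
\begin{equation*}
\mathcal{F} = \Sym^{m}\mathcal{E} \otimes K_{C} \otimes U
\end{equation*}
on $C$. Let $r^{+}$ and $r^{-}$ be the dimensions of the $+1$ and $-1$ eigenspaces of $\sigma$ on $\Sym^{m}\mathbb{C}^{\nu+1}$. Then $\deg \mathcal{F} = 8(r^{+} + r^{-})$. At a ramification point, $-1 \in G$ acts by $-1$ on the fibers of both $K_{C}$ and $U$. So its $(-1)$-eigenspace on the fiber of $\mathcal{F}$ has dimension $2r^{-}$.

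Let $\overline{\mathcal{F}}$ be the invariant part of the direct image of $\mathcal{F}$ on $\overline{C}$. Its pullback to $C$ is the subsheaf of $\mathcal{F}$ consisting of sections whose values at the four ramification points lie in the $(+1)$-eigenspaces. Therefore
\begin{equation*}
8 \deg \overline{\mathcal{F}} = 8(r^{+} + r^{-}) - 4 \cdot 2r^{-} = 8r^{+}.
\end{equation*}
Since $\overline{C}$ has genus one, Riemann--Roch gives $h^{0}(\overline{\mathcal{F}}) \geq r^{+}$. Finally, the squares of the monomials of degree $\lfloor m/2 \rfloor$ in an eigenbasis of $\sigma$ are $\sigma$-invariant. Multiplying them by a fixed vector of $\sigma$ when $m$ is odd, we find $r^{+} \geq \binom{\lfloor m/2 \rfloor + \nu}{\nu} \gtrsim (m+1)^{\nu}$.

(3) Consider any line bundle of class $\xi(m,v)$. Twisting $\Sym^{m}\mathcal{E} \otimes L_{C}$ down by five points gives a semistable bundle of negative degree. So the first factor in \eqref{kunneth} has dimension at most $5\binom{m+\nu}{\nu}$. In the coordinates $A \cong E \times E^{t}$ given by $w$ and the last $t$ projections, $L_{A}$ is the product of a bundle of degree $2$ and a numerically trivial bundle. So the second factor has dimension at most $2$. Thus the effective divisors of class $\xi(m,v)$ depend on at most $10\binom{m+\nu}{\nu} + \dim \Pic(Y)$ parameters. This number bounds the mobility count.
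\end{proof}

\subsection{Symmetric differentials}

The following positivity property will control the cycles inside the exceptional divisors of our blow-up.

\begin{lem} \label{symlem}
Let $L$ be a line bundle on $Y$ and let $s \geq 0$. If $\Sym^{s}\Omega_{Y} \otimes L$ has a non-zero section, then the class $sK_{Y} + L$ has $a \geq 0$ and $b \geq 0$.
\end{lem}

\begin{proof}
The bundle $\Omega_{Y}$ is filtered with quotients $K_{C}$, $\Omega_{P/C}$ and a trivial bundle. Thus $\Sym^{s}\Omega_{Y}$ is filtered with quotients $\Sym^{i}\Omega_{P/C} \otimes K_{C}^{j}$, where $i + j \leq s$. The Euler sequence embeds $\Sym^{i}\Omega_{P/C}$ in $\Sym^{i}\mathcal{E} \otimes \mathcal{O}_{P}(-i)$. Writing $L = \mathcal{O}_{P}(m) \otimes L_{C} \otimes L_{A}$, we conclude that
\begin{equation*}
H^{0}(C, \Sym^{i}\mathcal{E} \otimes \Sym^{m-i}\mathcal{E} \otimes K_{C}^{j} \otimes L_{C}) \otimes H^{0}(A,L_{A}) \neq 0
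\end{equation*}
for some $i$ and some $j \leq s$. Semistability gives $a(L) + s \geq 0$, and the second factor gives $b(L) \geq 0$. It remains to note that $K_{Y} = \mathcal{O}_{P}(-\nu-1) \otimes K_{C} \otimes \det \mathcal{E}$ has $a = 1$ and $b = 0$.
\end{proof}

\section{Codimension two classes} \label{cyclesec}

For $g \in G$ let $\Delta_{g} \subset Y \times Y$ be the graph of $g$. By Hironaka's theorem there is a sequence of blow-ups
\begin{equation*}
\phi: X \to Y \times Y
\end{equation*}
with centers over $\bigcup_{g} \Delta_{g}$, such that $X$ is smooth and dominates the blow-up of each $\Delta_{g}$. This $X$ is the variety $X_{\nu,t}$ of Theorem \ref{geomthrm}.

Set $k = 2d-2$. We call an irreducible $k$-fold $V \subset X$ \emph{exceptional} if $\phi_{*}V = 0$. Since $k > d$, every other $k$-fold is the strict transform of its image. For prime divisors $Z,Z' \subset Y$ we write $\langle Z,Z' \rangle$ for the strict transform of $Z \times Z'$. Then
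\begin{equation} \label{degreeformula}
\deg \langle Z,Z' \rangle \asymp \deg Z \cdot \deg Z'.
\end{equation}
To see this, choose an ample divisor on $X$ of the form $H = \phi^{*}H_{0} - F$, where $H_{0}$ is ample and $F$ is effective and lies over $\bigcup_{g} \Delta_{g}$. For $V \not\subset F$ we have $H^{k} \cdot V \leq \phi^{*}H_{0}^{k} \cdot V \lesssim H^{k} \cdot V$, and \eqref{degreeformula} follows.

\subsection{Linear functions on cycle classes}

Any bilinear form $Q$ on $N^{1}(Y)$ is given by a sum of exterior products of curve classes. Intersecting with its pullback defines a linear function $\lambda_{Q}$ on $N_{k}(X)$. It vanishes on exceptional subvarieties, and $\lambda_{Q}\langle Z,Z' \rangle = Q(Z,Z')$. The blow-up supplies further linear functions.

\begin{lem} \label{excesslem}
For each $g \in G$ there is a linear map $\delta_{g}: N_{k}(X) \to N^{1}(Y)$ such that:
\begin{enumerate}
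\item $\delta_{g} \langle Z,Z' \rangle$ equals $[Z]$ if $Z' = gZ$, and equals $0$ otherwise;
\item if $V$ is exceptional, then $\delta_{g}(V)$ has $a \leq 0$ and $b \leq 0$.
\end{enumerate}
\end{lem}

\begin{proof}
We push cycles forward to the blow-up of $\Delta_{g}$. After applying $g^{-1}$ to the second factor, it suffices to work on the blow-up $X_{1}$ of the diagonal. Let $\mathcal{D} = \mathbb{P}(\Omega_{Y})$ be its exceptional divisor, let $\eta = -\mathcal{D}|_{\mathcal{D}}$ be the tautological class, and let $p: X_{1} \to Y$ be the first projection. Define
\begin{equation*}
\delta(V) = p_{*}\left( (-\mathcal{D})^{d-2} \cdot \mathcal{D} \cdot V \right) \in N_{d-1}(Y).
\end{equation*}

Suppose $V$ is the strict transform of $Z \times Z'$. Then $\delta(V)$ is represented by a divisor supported on $Z \cap Z'$, so it vanishes if $Z \neq Z'$. If $Z = Z'$, then over the smooth locus of $Z$ the intersection $\mathcal{D} \cap V$ is the reduced $\mathbb{P}^{d-2}$-bundle $\mathbb{P}(\Omega_{Z})$. The class $\eta^{d-2}$ has degree one on its fibers, so $\delta(V) = [Z]$.

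An exceptional subvariety of $X$ pushes forward either to zero or to a positive multiple of a prime divisor $V$ in $\mathcal{D}$. Such a $V$ has class $s\eta + p^{*}L$ on $\mathcal{D}$, where $s \geq 0$ and $\Sym^{s}\Omega_{Y} \otimes L$ has a non-zero section. Since $p_{*}\eta^{d-1} = [Y]$ and $p_{*}\eta^{d} = K_{Y}$, we obtain
\begin{equation*}
\delta(V) = - p_{*}\left( \eta^{d-1} \cdot (s\eta + p^{*}L) \right) = -(sK_{Y} + L).
\end{equation*}
Now apply Lemma \ref{symlem}.
\end{proof}

\subsection{The face attached to a system of equations}

Fix a quadratic datum $(\Sigma,f)$ in $t$ variables.

\begin{prop} \label{faceprop}
There is an extremal collection $\mathcal{S}$ of $k$-folds in $X$ that contains every subvariety of type (I) below, and all of whose members are exceptional or of type (I) or (II).
\begin{enumerate}
\item[(I)] $\langle Z,Z' \rangle$, where $Z$ and $Z'$ are components of a single invariant effective divisor of class $\xi(f(v),v)$, for some $v \in \Sigma$ with $f(v) \geq 0$.
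\item[(II)] $\langle Z,Z' \rangle$, where $Z$ is a fiber of $Y \to A \xrightarrow{u} E$ for some primitive $u \in \mathbb{Z}^{t+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
We start with all $k$-folds and cut six times. We write $(m,a,M)$ and $(m',a',M')$ for the coordinates of $Z$ and $Z'$. A prime divisor is called \emph{null} if $a = b = 0$. By Lemma \ref{divisorlem}, a null divisor has $m = 0$ and $M \neq 0$. A pair $(Z,Z')$ is called \emph{coupled} if $Z$ is not null and $Z'$ lies in the orbit of $Z$. We write $\overline{Z}$ for the reduced sum of the orbit of $Z$.

\smallskip
\emph{Step 0.} Let $H_{1}$ and $H_{2}$ be the pullbacks to $X$ of an ample divisor on $Y$ under the two projections. Cut by $H_{1}^{d}H_{2}^{d-2} + H_{1}^{d-2}H_{2}^{d}$. This class is non-negative on all $k$-folds. It vanishes on a non-exceptional $k$-fold exactly when neither projection is dominant. What remains are the exceptional subvarieties and all the $\langle Z,Z' \rangle$.

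\smallskip
\emph{Step 1.} Set $Q_{1} = aa' + \frac{1}{2}(ab' + a'b) + bb'$ and
\begin{equation*}
\lambda = \lambda_{Q_{1}} - \frac{1}{8} \sum_{g \in G} (a + 2b) \circ \delta_{g}.
\end{equation*}
By Lemma \ref{excesslem}, $\lambda$ is non-negative on exceptional subvarieties. If $Z'$ is not in the orbit of $Z$, then $\lambda \langle Z,Z' \rangle = Q_{1}(Z,Z') \geq 0$, with equality exactly when $Z$ or $Z'$ is null.

Suppose $Z'$ is in the orbit of $Z$, and that this orbit has $e$ elements. Then $[Z] = [Z'] = \frac{1}{e}[\overline{Z}]$, and $Z' = gZ$ for exactly $8/e$ elements $g$. If $\bar{a}$ and $\bar{b}$ are the coordinates of $\overline{Z}$, we get
\begin{equation*}
e^{2} \lambda \langle Z,Z' \rangle = \bar{a}^{2} + \bar{a}\bar{b} + \bar{b}^{2} - \bar{a} - 2\bar{b} = \bar{a}(\bar{a}-1) + \bar{b}(\bar{a} + \bar{b} - 2).
\end{equation*}
On pairs of non-negative integers this expression is negative only at $(0,1)$, which is excluded by Lemma \ref{divisorlem}. Its zeros are $(0,0)$, $(1,0)$, $(0,2)$ and $(1,1)$. So we may cut by $\lambda$. The surviving pairs are those with a null member and the coupled pairs with $(\bar{a},\bar{b}) \in \{ (1,0),(0,2),(1,1) \}$.

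\smallskip
The remaining cuts are by functions $\lambda_{Q}$, so we need not consider the exceptional subvarieties again.

\smallskip
\emph{Step 2.} The form $Q_{2} = (a-b)(a'-b')$ vanishes on pairs with a null member and is a square on coupled pairs. Cutting by it leaves, among the coupled pairs, those with $(\bar{a},\bar{b}) = (1,1)$.

\smallskip
\emph{Step 3.} Set $Q_{3} = \tr(M)\tr(M') - \tr(MM')$. For positive semidefinite matrices $M = \sum u_{i}u_{i}^{T}$ and $M' = \sum u_{j}'u_{j}'^{T}$ we have
\begin{equation*}
Q_{3} = \sum_{i,j} \left( |u_{i}|^{2}|u_{j}'|^{2} - (u_{i} \cdot u_{j}')^{2} \right) \geq 0.
\end{equation*}
Equality holds exactly when one of the matrices is zero, or when both have rank one and are proportional. Cut by $Q_{3}$.

For a surviving coupled pair, the matrix of $\overline{Z}$ has rank one and has $00$ entry equal to $1$. So it equals $ww^{T}$ with $w = (1,v)$ and $v \in \mathbb{Q}^{t}$. Twice this matrix is integral. Thus each $2v_{i}^{2}$ is an integer, which forces $v \in \mathbb{Z}^{t}$. The surviving coupled pairs are therefore exactly those for which $\overline{Z}$ has a class of the form $\xi(\bar{m},v)$.

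\smallskip
\emph{Step 4.} The form $Q_{4} = (a-b)\tr(M') + (a'-b')\tr(M)$ vanishes on the surviving coupled pairs. Consider a surviving pair with a null member; by symmetry we may assume that $Z$ is null. By Step 3, $M'$ is a possibly zero multiple of $M$, so $b' = 0$. Hence $Q_{4} = a' \tr(M) \geq 0$, with equality exactly when $Z'$ is null too. Cut by $Q_{4}$.

In a surviving pair of null divisors, $M$ and $M'$ are positive multiples of the same matrix $uu^{T}$, with $u$ primitive. Then $Z$ comes from a prime divisor on $A$ which is numerically trivial on the fibers of $u$, and so is one of these fibers. Such pairs are of type (II).

\smallskip
\emph{Step 5.} In every surviving pair, $[Z']$ is now a positive multiple of $[Z]$. So we may cut by $\sum_{i} \ell_{i} \otimes \ell_{i}$ for any linear forms $\ell_{i}$ on $N^{1}(Y)$, and this imposes the equations $\ell_{i}(Z) = 0$. Let $f_{1},\ldots,f_{s}$ be the polynomials defining $\Sigma$ and let $f_{0} = f$. Write $f_{i}(v) = w^{T}S_{i}w$, where $w = (1,v)$ and $S_{i}$ is a symmetric rational matrix. Take
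\begin{equation*}
\ell_{0} = m - \tr(S_{0}M), \qquad \ell_{i} = \tr(S_{i}M) \quad (1 \leq i \leq s).
\end{equation*}
These forms vanish on $\xi(\bar{m},v)$ exactly when $v \in \Sigma$ and $\bar{m} = f(v)$. By Lemma \ref{sectionlem}.(1), the coupled pairs that survive are precisely those of type (I).
\end{proof}

\subsection{Counting points}

Theorem \ref{geomthrm} follows from Lemma \ref{facelem} and the next computation.

\begin{prop} \label{thetaprop}
Let $\rho = \rho(\Sigma,f)$. The members of the collection $\mathcal{S}$ of Proposition \ref{faceprop} cover a very general point, and
\begin{equation*}
\theta(\mathcal{S})^{-1} = \max \{ 1, \nu\rho/2 \}.
\end{equation*}
\end{prop}

\begin{proof}
Let $v \in \Sigma$ with $f(v) \geq 0$. Since $f(v) \lesssim h(v)$, we have $\| \xi(f(v),v) \| \asymp h(v)$. An orbit has at most eight elements, so \eqref{degreeformula} shows that every subvariety of type (I) attached to $v$ has degree $\asymp h(v)^{2}$.

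Suppose $f(v)$ is large. By Lemma \ref{sectionlem}.(2) there is an integer $N \gtrsim f(v)^{\nu}$ such that any $2N$ points of $Y$ lie on an invariant effective divisor $D$ of class $\xi(f(v),v)$. Given $N$ very general points of $X$, apply this to their $2N$ projections. The strict transform of $D \times D$ is then an $\mathcal{S}$-cycle through the given points. So
\begin{equation*}
\mu_{\mathcal{S}}(N) \lesssim h(v)^{2}.
\end{equation*}
As $f$ is unbounded on $\Sigma$, the members of $\mathcal{S}$ cover a very general point, and thus $\theta(\mathcal{S}) \leq 1$. If $\rho > 0$, letting $v$ run through a sequence that computes $\rho$ gives $\theta(\mathcal{S})^{-1} \geq \nu\rho/2$.

Conversely, fix $\epsilon > 0$ and a very general finite subset of $X$. Its first projection is very general in $Y$. An exceptional subvariety contains none of the points. A subvariety of type (II) contains at most one, since very general points have distinct images under every non-zero $u$. By Lemma \ref{sectionlem}.(3), the number of points on a subvariety $V$ of type (I) is
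\begin{equation*}
\lesssim (f(v)+1)^{\nu} \lesssim h(v)^{\nu(\rho + \epsilon)} \lesssim (\deg V)^{\nu(\rho+\epsilon)/2}.
\end{equation*}
Hence $\theta(\mathcal{S})^{-1} \leq \max \{ 1, \nu(\rho+\epsilon)/2 \}$.
\end{proof}

\section{Growth of integer points} \label{arithsec}

In this section a \emph{system} is a finite set of polynomial equations with integer coefficients, and unknowns range over $\mathbb{Z}$. We allow inequalities, writing $F \geq 0$ as the statement that $F$ is a sum of four squares. For given values of the old unknowns, the new ones have finitely many possible values, all bounded by $\sqrt{F}$.

\subsection{Pell equations}

We recall some standard facts (see \cite{jm91}). For $a \geq 2$, the non-negative solutions of $x^{2} - (a^{2}-1)y^{2} = 1$ are the pairs $(x_{l}(a),y_{l}(a))$ defined for $l \geq 0$ by
\begin{equation*}
x_{l}(a) + y_{l}(a)\sqrt{a^{2}-1} = \left(a + \sqrt{a^{2}-1}\right)^{l}.
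\end{equation*}
The function $y_{l}$ is an even or odd integer polynomial with $y_{l}(1) = l$, so that $y_{l}(a) \equiv l \pmod{a-1}$. We have $x_{l}(a) \geq a^{l}$ and
\begin{equation} \label{pellbound}
(2a-1)^{l} \leq y_{l+1}(a) \leq (2a)^{l}.
\end{equation}

\begin{exmple} \label{pellexample}
Fix $q \geq 1$. Let $\Sigma$ be the set of $v = (a,x,y,z,u)$ satisfying
\begin{equation*}
z = ay, \qquad x^{2} - z^{2} + y^{2} = 1, \qquad y = q + u(a-1),
\end{equation*}
and let $f = ax$. If $|a| > 2q+1$, then $(|x|,|y|) = (x_{l}(|a|),y_{l}(|a|))$ for some $l \equiv \pm q \pmod{a-1}$. This forces $l \geq q$, so $|a| \leq |x|^{1/q}$. Thus $|f| \lesssim h^{(q+1)/2q}$ on all of $\Sigma$. The positive solutions with $l = q$ and $a \to \infty$ have $f \asymp a^{q+1}$ and $h \asymp a^{2q}$. Hence $\rho(\Sigma,f) = (q+1)/2q$, as claimed in Example \ref{pellintro}.
\end{exmple}

For Theorem \ref{ariththrm} we must determine the index $l$ exactly, and not just modulo $a-1$. We must also keep the auxiliary unknowns small, since they contribute to $h$.

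\begin{lem} \label{indexlem}
There are a system $\Psi(a,l,y;w)$ and an integer $R$ such that:
\begin{enumerate}
\item every solution has $a \geq 2$, $l \geq 1$ and $y = y_{l}(a)$;
\item for each $(a,l,y)$ there are only finitely many solutions $w$;
\item if $l \geq 1$, $a \geq R^{l}$ and $y = y_{l}(a)$, then there is a solution in which every entry of $w$ has absolute value at most $(ay)^{R}$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the elliptic curve $\mathsf{Y}^{2}\mathsf{Z} + \mathsf{Y}\mathsf{Z}^{2} = \mathsf{X}^{3} - \mathsf{X}\mathsf{Z}^{2}$. Its group of rational points is infinite cyclic, generated by $Q_{0} = (0:0:1)$ \cite[curve 37A1]{cremona97}. For a rational point $Q$ with coprime integer coordinates set $\Ht(Q) = \mathsf{X}^{2} + \mathsf{Y}^{2} + \mathsf{Z}^{2}$. By the theory of the canonical height \cite[Section VIII.9]{silverman09}, there is a constant $\beta > 0$ such that
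\begin{equation} \label{heightformula}
\log \Ht(nQ_{0}) = \beta n^{2} + O(1).
\end{equation}

Let $a_{0} \geq 2$ be a constant to be chosen below. The system $\Psi$ states that
\begin{equation*}
a \geq a_{0}, \quad 1 \leq l < a, \quad y \geq 1, \quad x^{2} - (a^{2}-1)y^{2} = 1, \quad y = l + u(a-1),
\end{equation*}
and that there is a rational point $Q \notin \{0, \pm Q_{0}\}$ with
\begin{equation} \label{heightconditions}
y \leq \Ht(Q), \qquad \Ht(Q + Q_{0}) \leq a \Ht(Q), \qquad \Ht(Q - Q_{0}) \leq a \Ht(Q).
\end{equation}
These conditions can be expressed by a system. Each of $Q$ and $Q \pm Q_{0}$ is represented by an integer triple. Coprimality is expressed by a relation $u_{1}\mathsf{X} + u_{2}\mathsf{Y} + u_{3}\mathsf{Z} = 1$ with $|u_{i}| \leq 2(\mathsf{X}^{2} + \mathsf{Y}^{2} + \mathsf{Z}^{2})$. A relation with this bound exists for every coprime triple, as one sees by reducing two of the $u_{i}$ modulo the remaining coordinate, chosen to be the largest. The condition $Q \notin \{0,\pm Q_{0}\}$ says that $\mathsf{X}^{2} \geq 1$. For such $Q$, the addition formula gives the points $Q \pm Q_{0}$ by fixed homogeneous polynomials in the coordinates of $Q$. Proportionality of two triples is the vanishing of their $2 \times 2$ minors.

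Take a solution and write $Q = nQ_{0}$. The last two conditions in \eqref{heightconditions} give
\begin{equation*}
\beta(2|n|+1) \leq \log a + O(1).
\end{equation*}
So there are finitely many choices of $Q$ for each $a$, which proves (2). The first condition now gives $\log y \lesssim (\log a)^{2}$, with a constant independent of $a_{0}$. We know that $y = y_{l'}(a)$ for some $l' \geq 1$, and \eqref{pellbound} yields $l' \lesssim \log a$. Choose $a_{0}$ so large that this forces $l' < a$. Then $l$ and $l'$ lie in $[1,a-1]$ and are congruent modulo $a-1$. So they are equal, which proves (1).

For (3), take $R \geq a_{0}$, so that $a \geq a_{0}$ and $l < a$. Let $n \geq 2$ be minimal with $\Ht(nQ_{0}) \geq y$, and set $Q = nQ_{0}$. By \eqref{heightformula} we have $n \lesssim 1 + \sqrt{\log y}$ and $\log \Ht(Q) \lesssim 1 + \log y$. By \eqref{pellbound},
\begin{equation*}
\log y \leq 2l \log a \leq \frac{2(\log a)^{2}}{\log R}.
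\end{equation*}
Since also $\log a \geq \log R$, we get $n \lesssim \log a / \sqrt{\log R}$ with a constant independent of $R$. For $R$ large enough, \eqref{heightformula} therefore implies \eqref{heightconditions}. All the unknowns are then bounded by a fixed power of $ay$, and we enlarge $R$ so that it exceeds the exponent.
\end{proof}

\subsection{Computably enumerable sets}

A system $\Phi(z;w)$ is a \emph{finite-fold representation} of a set $\mathcal{U}$ of tuples if it has no solution $w$ when $z \notin \mathcal{U}$, and has a finite non-zero number of solutions when $z \in \mathcal{U}$.

\begin{prop}[\cite{openai26}] \label{finitefold}
Every computably enumerable set of tuples of natural numbers has a finite-fold representation.
\end{prop}

\begin{proof}
By \cite{mat74} (see also \cite{jm84}), such a set has a representation with a unique tuple of witnesses in the natural numbers, provided that relations of the form $z = 2^{u}$ are allowed in addition to polynomial equations. It therefore suffices to give a finite-fold representation of $z = 2^{u}$.

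Choose $e \geq 2$ with $2^{e} \geq R$. Consider the conditions $0 \leq u < z$ and $a = (2z)^{e}$, together with
\begin{equation*}
\Psi(a,u+1,y;w), \qquad \Psi(2a,u+1,y';w'), \qquad -y < 2(y' - zy) < y.
\end{equation*}
There are finitely many solutions for each $(u,z)$. When $0 \leq u < z$ we have $a \geq 4z^{2}$, and \eqref{pellbound} shows that the ratio $r = y_{u+1}(2a)/y_{u+1}(a)$ satisfies
\begin{equation*}
|r - 2^{u}| \leq \frac{2^{u}u}{a} \leq \frac{2^{u}}{4z}.
\end{equation*}
If $z = 2^{u}$, then $a \geq R^{u+1}$ and $|r - z| \leq 1/4$, so a solution exists. Conversely, a solution gives $|r - z| < 1/2$. Then $\frac{3}{4} 2^{u} \leq r < z + \frac{1}{2}$, so $2^{u} \leq 2z$. Thus $|r - 2^{u}| \leq 1/2$, and $z = 2^{u}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ariththrm}]
Let $\mathcal{U}$ be the set of tuples $(e,j,p,q,z)$ of natural numbers such that the $e$th Turing machine halts on input $j$ with output $(p,q)$, and $z = R^{q+1}$. This set is computably enumerable. Let $\Phi(e,j,p,q,z;w)$ be a finite-fold representation, and consider the system
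\begin{gather*}
\Phi(e,j,p,q,z;w), \qquad a = e + j + z + |w|^{2}, \\
\Psi(a,p+1,y;w'), \qquad \Psi(a,q+1,y';w'').
\end{gather*}
Let $D$ be the largest degree of its equations. Add an unknown for each monomial of degree at most $D$, along with the quadratic equations that define these monomials recursively. The original equations then become linear. Set $N = 2RD$, and in the same way add unknowns for the powers of $y$ and $y'$ up to the $N$th. We obtain a system of equations of degree $\leq 2$ in some fixed number $t$ of unknowns $v$. Order them so that $v_{1} = y^{N}$, and set $f = v_{1}^{2}$.

Now let $\rho \in (0,1]$ be limsup-computable. After truncating the approximating sequence, we can write $\rho = \limsup p_{j}/q_{j}$ for a computable sequence of pairs of integers with $1 \leq p_{j} \leq q_{j}$. Add the linear equation which sets $e$ equal to the index of a machine computing this sequence. Let $\Sigma$ be the resulting set of solutions.

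For each $j$ there are only finitely many solutions, and they have $(p,q) = (p_{j},q_{j})$. Hence $|v| \to \infty$ in $\Sigma$ if and only if $j \to \infty$. In that case $a \to \infty$, and \eqref{pellbound} gives
\begin{equation*}
\frac{\log y}{\log y'} = \frac{p_{j}}{q_{j}} + o(1).
\end{equation*}
Every solution has $f(v) = y^{2N}$ and $h(v) \geq (y')^{2N}$. So the upper limit defining $\rho(\Sigma,f)$ is at most $\rho$.

For the opposite inequality, fix $j$ and choose a solution of $\Phi$. Then $a \geq R^{q+1} \geq R^{p+1}$, so Lemma \ref{indexlem}.(3) applies to both copies of $\Psi$. Moreover $a \leq y \leq y'$. We obtain a solution in which all the original unknowns have absolute value at most $(y')^{2R}$. All coordinates of $v$ then have absolute value at most $(y')^{N}$, so $h(v) \lesssim (y')^{2N}$. Thus $f$ is unbounded on $\Sigma$ and $\rho(\Sigma,f) = \rho$.
\end{proof}

\section{Values of the Iitaka dimension}

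\subsection{Realization}

\begin{proof}[Proof of Theorem \ref{singlethrm}]
Let $t$ be as in Theorem \ref{ariththrm} and set $\nu = B$. Take $X = X_{B,t}$ if $c = 2$, and $X = X_{B,t} \times \mathbb{P}^{B}$ if $c > 2$. In both cases $\dim X \leq 3B + 2t + 4$.

Given a limsup-computable $x \in [c,B]$, define
\begin{equation*}
\theta = \frac{c}{x} - \frac{c-2}{B} \in \left[ \frac{2}{B}, 1 \right], \qquad \rho = \frac{2}{B\theta} \in \left[ \frac{2}{B}, 1 \right].
\end{equation*}
On $[c,B]$ the number $\rho$ is a continuous increasing rational function of $x$ with rational coefficients. Applying this function to an approximating sequence for $x$, truncated to $[c,B]$, shows that $\rho$ is limsup-computable.

By Theorem \ref{ariththrm} and Proposition \ref{thetaprop}, there is an extremal collection $\mathcal{S}$ of codimension two subvarieties of $X_{B,t}$ with $\theta(\mathcal{S}) = \theta$. If $c > 2$, apply Lemma \ref{productlem} with $e = c-2$. In both cases we obtain an extremal collection of codimension $c$ subvarieties of $X$ whose exponent is $c/x$. Lemma \ref{facelem} now gives a class with Iitaka dimension $x$.
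\end{proof}

\subsection{The computability constraint}

A positive Iitaka dimension is at least the codimension by \cite[Proposition 3.4]{lehmann17}. So the following statement completes the proof of Theorem \ref{mainthrm}.

\begin{prop}
Let $X$ be a complex projective variety and let $\alpha \in N_{k}(X)_{\mathbb{Z}}$. If $\kappa(\alpha) > 0$, then $\kappa(\alpha)$ is limsup-computable.
\end{prop}

\begin{proof}
By \cite[Theorem 3.8 and Lemma 3.1]{lehmann17}, a resolution of $X$ carries an integral class of $k$-cycles with the same Iitaka dimension. So we may assume that $X$ is smooth, of dimension $n$. We claim that the set
\begin{equation*}
\mathcal{R} = \{ (j,N) \mid j \geq 2, \ 1 \leq N \leq \mc(j\alpha) \}
\end{equation*}
is computably enumerable.

Choose subvarieties $T_{1},\ldots,T_{s}$ whose classes span $N_{n-k}(X)$, and finite locally free resolutions $\mathcal{F}_{i,\bullet}$ of their structure sheaves. For a $k$-dimensional subvariety $V$, Riemann--Roch gives
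\begin{equation} \label{eulerformula}
V \cdot T_{i} = \sum_{l} (-1)^{l} \chi(V, \mathcal{F}_{i,l}|_{V}).
\end{equation}
Choose also a projective embedding of $X$ and a finite morphism $X \to \mathbb{P}^{n}$. All these data are defined over an algebraically closed subfield $K \subset \mathbb{C}$ of finite transcendence degree.

Choose complex numbers $z_{il}$, for $i \geq 1$ and $1 \leq l \leq n$, which are algebraically independent over $K$. Let $\Omega \subset \mathbb{C}$ be the algebraic closure of the field they generate over $K$. By \cite{rabin60}, $\Omega$ has a computable presentation in which the $z_{il}$ form a computable sequence. The finitely many coefficients of our data, and the integers $\alpha \cdot T_{i}$, can be built into an algorithm. By searching we can compute, for each $i$, a point $x_{i} \in X(\Omega)$ lying over $(1:z_{i1}:\cdots:z_{in})$. Each tuple $(x_{1},\ldots,x_{N})$ is generic in $X^{N}$ over $K$.

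The locus of $N$-tuples lying on an effective cycle of class $j\alpha$ is closed. It is defined over $K$, because the components of the Chow variety are. Therefore $\mc(j\alpha) \geq N$ if and only if $x_{1},\ldots,x_{N}$ lie on such a cycle. By the Nullstellensatz the cycle can then be taken to be defined over $\Omega$.

Over a computable algebraically closed field one can test homogeneous ideals for primality and compute Hilbert polynomials of graded modules (see \cite{seidenberg74}). So we can list all effective $k$-cycles over $\Omega$, compute their numerical classes by \eqref{eulerformula}, and test which of the $x_{i}$ they contain. This proves the claim.

Since $\kappa(\alpha) > 0$, the set $\mathcal{R}$ is infinite. List it computably and without repetition as $(j_{i},N_{i})$. There are only finitely many pairs for each $j$, so $j_{i} \to \infty$, and \eqref{logformula} gives
\begin{equation*}
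\kappa(\alpha) = \limsup_{i \to \infty} \, (n-k) \frac{\log N_{i}}{\log j_{i}}.
\end{equation*}
Replacing the $i$th term by a computed rational number within $1/i$ of it finishes the proof.
\end{proof}

\end{document}
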